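\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\qed}{\quad\hbox{\vrule width 4pt height 6pt depth 1.5pt}}
\def\bE{\mathbb E}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bT{\mathbb T}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cB{\mathcal B}
\def\eps{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title{Brownian motion on doubling spaces:\\ the sharp cost of changing the distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how much the distance of a doubling metric space must be distorted before it can index
a L\'evy Brownian motion, that is, before it becomes of negative type.
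For spaces with $n$ points and doubling constant $K$, the worst case distortion is shown to be
of exact order $\sqrt{\log K\,\log n}$ as soon as $K$ exceeds a fixed iterated logarithm of $n$.
This is also the cost of an embedding in Hilbert space, and the same order follows for embeddings in $L^1$.
For bounded $K$ the order is determined up to an iterated logarithm.
As an application we construct a compact Dirichlet space, with the doubling property and the Poincar\'e inequality,
on which no equivalent distance admits a fractional Brownian field of any index, or a Mat\'ern covariance.
\end{abstract}

\noindent
{\it Gaussian processes, negative definite kernels, doubling spaces, bi-Lipschitz distortion.}\\
{\it MSC 60G15, 60G22, 46B85, 30L05}

\section{Introduction}

Gaussian fields whose increments are prescribed by a distance go back to L\'evy \cite{Levy},
and have since been studied on many geometries (see for instance \cite{Gangolli}, \cite{Istas}, \cite{Venet}).
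Together with the covariances that depend only on the distance, they are among the first models
used in spatial statistics and in kernel methods (see \cite{RW}, \cite{FLH}).

With manifolds and networks in view, Kerkyacharian, Ogawa, Petrushev and Picard \cite{KOPP}
developed a regularity theory for Gaussian processes on doubling Dirichlet spaces, in which smoothness is measured
by the distance $\rho$ of the domain.
Their leading examples are the Brownian and fractional Brownian motions of the interval and the sphere,
for which $\bE(Z_x-Z_y)^2=\rho(x,y)^\alpha$.
On other spaces such fields often fail to exist, as happens already on flat tori \cite{Zhou}.
But existence is a fragile property of $\rho$, whereas the doubling condition and the Lipschitz classes
are unaffected when $\rho$ is replaced by an equivalent distance.
One is thus led to ask by how much the distance has to be changed.

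The distances that index a Brownian motion are the metrics of negative type.
They are also the feasible points of the Goemans--Linial relaxation of the sparsest cut problem,
and so the same question is a basic one in the theory of metric embeddings (see \cite{Naor}).
An $n$-point space with doubling constant $K$ embeds in Hilbert space with distortion
$O(\sqrt{\log K\log n})$ (see \cite{GKL}, \cite{KLMN}), and this gives an upper bound.
For Hilbert space the bound is sharp, by Jaffe, Lee and Moharrami \cite{JLM}.
For the larger class of subsets of $L^1$ and bounded $K$, it was shown to be sharp by Naor and Young \cite{NY},
after work of Cheeger and Kleiner \cite{CK} and of Lee and Sidiropoulos \cite{LS}.
Its sharpness for $L^1$ and general $K$ is conjectured in \cite[\S1.2]{NY}.

There are reasons to expect the still larger class of negative type metrics to do much better.
The Heisenberg group, which is the extremal example in \cite{NY}, has an equivalent metric of negative type \cite{LN}.
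Moreover, by Assouad's theorem \cite{Assouad}, every doubling space carries a Gaussian process
with $\bE(Z_x-Z_y)^2$ comparable to $\rho(x,y)$. Only the triangle inequality for this variance is missing.
The lower bounds we know of in the literature are of two kinds.
Expanders require distortion of order $\log n$ (see \cite{LLR}), but have a huge doubling constant.
Lee and Moharrami \cite{LM} found spaces that satisfy the conclusion of Assouad's theorem
and require distortion $(\log n)^{1/4-o(1)}$.

We show that nothing is gained in the worst case.
The cost of Brownian motion is of exact order $\sqrt{\log K\log n}$ whenever $K$ is at least
$\log n$, or $\log\log n$, or any fixed iterate of the logarithm.
In that range this also proves the conjecture of Naor and Young.
For bounded $K$ we lose only an iterated logarithm, and the exponent $1/4$ of \cite{LM} becomes the optimal $1/2$.
The method also excludes fractional Brownian fields of arbitrarily small index, within the setting of \cite{KOPP}.

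The main tool is an amplification theorem, which multiplies the cost of an arbitrary finite space by $\sqrt k$
and roughly raises its size to the power $k$.
Several of its ingredients have antecedents.
The accumulation of stretch over scales is the argument for the diamond and Laakso graphs \cite{NR}, \cite{Laakso}.
A two-dimensional base appears in \cite{LS}, and expanders are placed inside a recursive construction in \cite{JLM}.
The arguments in \cite{LS} and \cite{NY} analyse the cuts that make up an $L^1$ metric, and these are not available here.
We use instead an inequality for negative definite functions on $\bR^3$, which comes from subharmonicity in the plane.
It is a quantitative relative of the theorems of Zastavnyi \cite{Zast} and Koldobsky \cite{Kold}
on norms that are flat in one direction.

Sections~\ref{sec:back} and \ref{sec:setting} collect the background on Brownian fields and on doubling and Dirichlet spaces.
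Section~\ref{sec:main} contains the main theorem and the proof of its quantitative parts.
Section~\ref{sec:dir} gives the application to Dirichlet spaces.
Section~\ref{sec:ex} treats embeddings in $L^1$ and approximate Brownian motions.

\section{Fractional Brownian fields: Background}\label{sec:back}

\subsection{Negative definite kernels}

A symmetric function $\psi$ on $M\times M$, vanishing on the diagonal, is {\em negative definite} (N.D.) if
$\sum_{i,j}a_ia_j\psi(x_i,x_j)\le0$ for all finite families with $\sum_ia_i=0$.
We use the following classical facts (see \cite{Schoenberg}, \cite{BCR}).
The kernel $\psi$ is N.D. if and only if $\psi(x,y)=\|\Xi(x)-\Xi(y)\|^2$ for a map $\Xi$ into a Hilbert space.
Equivalently, $\psi(x,y)=\bE(Z_x-Z_y)^2$ for a centered Gaussian process $Z$.
The N.D. kernels form a convex cone, closed under pointwise limits,
and $\psi^\beta$ is N.D. whenever $\psi$ is N.D. and $0<\beta\le1$.

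Thus a metric space $(M,\rho)$ indexes a fractional Brownian field of Hurst index $\alpha/2$
exactly when $\rho^\alpha$ is N.D. The case $\alpha=1$ is L\'evy's Brownian motion.

\subsection{The cost of a Brownian field}

\begin{definition}
For $0<\alpha\le2$, the cost $b_\alpha(M)$ of a metric space $(M,\rho)$ is the infimum of the numbers $D\ge1$
for which there is a metric $\rho'$ on $M$ such that
$$
D^{-1}\rho\le\rho'\le\rho\qquad\hbox{and}\qquad (\rho')^\alpha\ \hbox{is N.D.}
$$
If there is no such $D$, then $b_\alpha(M)=\infty$.
\end{definition}

The cost is invariant under rescaling, does not increase on passing to a subset, and is nondecreasing in $\alpha$.
The number $b_2(M)$ is the least distortion of an embedding of $M$ in Hilbert space.

\section{Doubling spaces and Dirichlet structure}\label{sec:setting}

\subsection{Doubling spaces}

A metric space is {\em $K$-doubling}, $K\ge2$, if every closed ball is covered by at most $K$ closed balls of half its radius.
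The {\em size} of a finite metric space with at least two points is the larger of its cardinality and
the ratio of its diameter to its least nonzero distance. We need two known estimates.

\begin{proposition}\label{prop:known}
$(a)$ {\rm\cite{KLMN}} If $M$ is $K$-doubling and has $n\ge2$ points, then $b_2(M)\le C\sqrt{\log K\log n}$.

$(b)$ For all $K\ge K_0$ there is a $K$-doubling space $M$ of size at most $K$ with $b_1(M)\ge c\log K$.
\end{proposition}

Part (b) is the expander bound of \cite{LLR}.
Take a $3$-regular graph with a uniform spectral gap and between $K/2$ and $K$ vertices.
The gap bounds the mean of $\|\Xi(x)-\Xi(y)\|^2$ over all pairs by a constant times its mean over edges,
while the mean graph distance is at least $c\log K$.

\subsection{Dirichlet spaces}

Let $\mu$ be a Radon measure with full support on a compact connected space $M$.
Let $\cE(f)=\int\Gamma(f,f)\,d\mu$ be a regular, strongly local Dirichlet form on $L^2(M,\mu)$, with $\cE(1)=0$.
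Following \cite{Sturm}, \cite{CKP}, \cite{KOPP}, we speak of a {\em compact Dirichlet space} when the following hold.

\begin{enumerate}
\item The intrinsic distance $\rho(x,y):=\sup\{f(x)-f(y):\ f\ \hbox{continuous},\ \Gamma(f,f)\le1\}$
is a metric that induces the topology of $M$.
\item {\em Doubling:} $\mu(B(x,2r))\le C\mu(B(x,r))$ for all balls.
\item {\em Poincar\'e inequality:}
$\inf_{a\in\bR}\int_B(f-a)^2d\mu\le Cr^2\int_B\Gamma(f,f)\,d\mu$ for all balls $B$ of radius $r$.
\end{enumerate}

\noindent
{\em Notation.}
The letters $c,C$ denote positive constants whose values may change from line to line.
They are absolute unless stated otherwise.
We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ for the maximum norm and for the distance it induces on
$\bT^2:=\bR^2/\bZ^2$.
We put $\log^{(1)}t:=\max\{1,\log t\}$ and $\log^{(\ell+1)}t:=\log^{(1)}(\log^{(\ell)}t)$.
Two metrics are {\em equivalent} if their ratio is bounded above and below by positive constants.

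\section{Main result}\label{sec:main}

\subsection{Main Theorem}

Let $\cB_\alpha(n,K)$ be the supremum of $b_\alpha(M)$ over all $K$-doubling spaces $M$ with at most $n$ points.

\begin{theorem}\label{MAIN}
$(a)$ For every $\ell\ge1$ there are constants $c_\ell,K_\ell>0$ such that, for $1\le\alpha\le2$ and $K_\ell\le K\le n$,
$$
c_\ell\min\Big\{1,\frac{\log K}{\log^{(\ell)}n}\Big\}^{1/2}\sqrt{\log K\log n}
\;\le\;\cB_\alpha(n,K)\;\le\;C\sqrt{\log K\log n}.
$$
In particular, $\cB_\alpha(n,K)$ is of exact order $\sqrt{\log K\log n}$ when $\log K\ge\log^{(\ell)}n$.

$(b)$ There is an absolute constant $K_*$ such that, for every $0<\alpha<1$ and all large $n$,
$$
\cB_\alpha(n,K_*)\ge c_\alpha\Big(\frac{\log n}{\log\log n}\Big)^{1/(3-\alpha)}.
$$

$(c)$ There is a compact Dirichlet space $(M,\rho)$ with $b_\alpha(M)=\infty$ for all $\alpha>0$.
Furthermore, let $\rho'$ be any metric equivalent to $\rho$, and let $f$ be a continuous function such that
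$f(0)-f(r)$ is positive for small $r>0$ and regularly varying at $0$ with positive index.
Then $f(\rho'(x,y))$ is not a covariance on $M$.
\end{theorem}

\begin{remark}
The upper bound in $(a)$ is Proposition~\ref{prop:known}. Two points are left open.
For bounded $K$ we do not know whether the iterated logarithm in $(a)$ can be removed.
For $\alpha<1$ the best exponent in $(b)$ lies between $1/(3-\alpha)$ and $1/2$, and we do not determine it.
\end{remark}

Part (a) will be obtained by iterating the following result.

\begin{theorem}[Amplification]\label{thm:amp}
There is an absolute constant $C_0\ge1$ with the following property.
If $Y$ is a $K$-doubling space of size at most $m$ and $k\ge1$ is an integer,
then there is a $K^{C_0}$-doubling space $X$ of size at most $(mk)^{C_0k}$ such that
$$
b_1(X)\ge C_0^{-1}\sqrt k\;b_1(Y).
$$
\end{theorem}

The space $X$ will be a union of discretized flat tori, which we call sheets.
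At each of $k$ scales the sheets fill up thin slabs $\bT^2\times e$, where $e$ is an edge of a graph built from $Y$,
and they cross these slabs with several slopes.
A metric of negative type must stretch the edges, because $Y$ is costly.
We show that it must then stretch the tilted sheets more than the horizontal ones.
Mean stretch cannot decrease under subdivision, so these gains add up over the $k$ scales.

The next four subsections prepare the proof.

\subsection{An inequality for negative definite functions on $\bR^3$}

\begin{lemma}\label{lem:sub}
Let $0<\alpha\le1$, let $\nu$ be a finite positive measure on $\bR^2\times\bR$, and put
$$
\psi(v,t):=\int\big(1-\cos(\xi\cdot v+\zeta t)\big)\,d\nu(\xi,\zeta),\qquad v\in\bR^2,\ t\in\bR.
$$
Assume that $\psi(v,t)\le2|v|^\alpha$ whenever $|t|\le|v|/2$, and that $\psi(0,T)\ge26$ for some $T\ge1$.
If $w$ is uniformly distributed on the circle $|w|=1/2$, then
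$$
I:=\int_{\bR^2}\bE_w\big[\psi(v,w\cdot v)-\psi(v,0)\big]\,\frac{\exp(-|v|^2/2)}{|v|^2}\,dv\ \ge\ \frac1{T^2}.
$$
\end{lemma}

\noindent
{\bf Proof.}
Consider the smooth nonnegative function
$$
U(\xi):=\int_{\bR^2}(1-\cos\xi\cdot v)\,\frac{\exp(-|v|^2/2)}{|v|^2}\,dv,
\qquad\hbox{for which}\qquad \Delta U(\xi)=2\pi\exp(-|\xi|^2/2).
$$
Both terms of $I$ are finite by the bound on $\psi$, and Tonelli's theorem gives
$$
I=\int\big[\bE_wU(\xi+\zeta w)-U(\xi)\big]\,d\nu(\xi,\zeta).
$$
The mean of $U$ over the circle with center $\xi$ and radius $r$ has derivative
$(2\pi r)^{-1}\int_{B(\xi,r)}\Delta U$ with respect to $r$.
This derivative is always positive, and it is at least $\pi\exp(-2)\,r$ if $|\xi|\le1$ and $r\le1$.
Hence the bracket is nonnegative, and for $|\xi|\le1$ it is at least
$$
\frac\pi8\exp(-2)\min\{\zeta^2,4\}\ \ge\ \frac1{20}\min\{\zeta^2,4\}\ \ge\ \frac{1-\cos T\zeta}{10\,T^2}.
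$$
Consequently,
$$
I\ge\frac{\psi(0,T)-2\nu\{|\xi|>1\}}{10\,T^2}.
$$
Finally, if $g$ is a standard Gaussian vector in $\bR^2$, then
$$
\big(1-\exp(-1/2)\big)\,\nu\{|\xi|>1\}\le\bE\psi(g,0)\le2\,\bE|g|^\alpha\le2\sqrt2 .
$$
Thus $\nu\{|\xi|>1\}\le8$, and the lemma follows. \qed

\subsection{The fibre}

We first replace $Y$ by a union of segments.
The construction is a version of the hyperbolic filling of \cite{BP}.

\begin{lemma}\label{lem:fibre}
Let $Y$ be $K$-doubling and of size at most $m$.
There is a subset $F$ of a normed space, of diameter at most $1$, which is a union of at most $m^6$ segments, called edges.
Write $d_F$ for the distance of the norm, $|e|$ for the length of an edge $e$, and $V$ for the set of endpoints of edges.
The following hold.

$(i)$ Each edge $e$ has a period $\lambda_e\in[1/(2m),1]$, which is a power of $2$,
and a $\lambda_e$-periodic parametrization $\gamma_e:\bR\to e$.
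It runs from one endpoint to the other during $[0,\lambda_e/2]$ and then back,
at the constant speed $2|e|/\lambda_e\in[1/8,1]$.

$(ii)$ $F$ is $K^C$-doubling, and a ball of radius $r$ meets at most $K^C$ edges with $\lambda_e\ge r/4$.

$(iii)$ There is a probability $\varpi$ on the set of edges such that every N.D. metric $\delta\ge d_F$ on $V$ satisfies
$$
\sum_e\varpi(e)\,\frac{\delta(e)}{|e|}\ge\frac{b_1(Y)}{10},
$$
where $\delta(e)$ is the $\delta$-distance between the endpoints of $e$.
\end{lemma}

\noindent
{\bf Proof.}
Rescale $Y$ so that its least nonzero distance is $1$, and embed it isometrically in some $\bR^N$ with the maximum norm.
Let $L$ be the integer with $m\le2^L<2m$.
Put $Y_0:=Y$, and for $1\le i\le L$ let $Y_i$ be a maximal subset of $Y_{i-1}$ with mutual distances at least $2^i$.
The vertices are the points $(a,2^i)\in\bR^{N+1}$ with $a\in Y_i$.
An edge of order $i$ is a segment joining two distinct vertices $(a,2^i)$ and $(a',2^{i'})$
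with $i'\in\{i,i+1\}$ and $\|a-a'\|\le8\cdot2^i$.
Its length lies in $[2^i,8\cdot2^i]$, and we give it the period $16\cdot2^i$.
There are at most $(2m^2)^2\le m^6$ edges.
We let $F$ be their union, rescaled (together with the periods) by the factor $2^{-L-4}$. This gives (i).
The rest is proved before this last rescaling.

(ii) Fix a ball of radius $r$, and consider first the edges of order $i$, with $2^i\ge r/64$, that meet it.
On an edge of order $i$ the last coordinate lies in $[2^i,2^{i+1}]$.
So if two such orders $i\le i'$ occur, then $2^{i'}\le2^{i+1}+2r\le130\cdot2^i$, and at most $8$ orders occur.
For a given order $i$, the endpoints project to a $2^i$-separated subset of $Y$ of diameter at most $144\cdot2^i$,
which has at most $K^9$ points.
Hence there are at most $K^C$ such edges. Each meets the ball in a segment, which splits into four pieces of diameter at most $r/2$.

The other edges lie within distance $r/8$ of $Y\times\{0\}$.
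The points of $Y\times\{0\}$ within $r/8$ of the ball split into $K^C$ sets of diameter at most $r/4$.
So the part of the ball on these edges splits into $K^C$ sets of diameter at most $r/2$. This proves (ii).

(iii) Identify $Y$ with $Y\times\{1\}$. Let $a,a'\in Y$ and $2^i\le\|a-a'\|<2^{i+1}$.
Choose $a_0=a$ and $a_l\in Y_l$ with $\|a_l-a_{l-1}\|<2^l$ for $1\le l\le i$, and choose $a'_l$ in the same way.
Then $\|a_i-a'_i\|<6\cdot2^i$.
So the vertices $(a_l,2^l)$ and $(a'_l,2^l)$ form a path of edges from $a$ to $a'$,
of length at most $10\cdot2^i\le10\|a-a'\|$.

It follows that no N.D. metric $\delta\ge d_F$ on $V$ has $\delta(e)<b_1(Y)|e|/10$ for all $e$,
since its restriction to $Y$ would have distortion less than $b_1(Y)$.
In other words, the convex set of all vectors $(\delta(e)/|e|)_e$ is disjoint from
the open convex set of vectors whose coordinates are all less than $b_1(Y)/10$.
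A functional separating these sets has nonnegative coefficients. After normalization it is the required $\varpi$. \qed

\subsection{The amplified space}\label{subsec:space}

Let $Y$, $m$ and $F$ be as in Lemma~\ref{lem:fibre}. Fix $k\ge1$ and a power of two $q\ge4m$, and put
$$
Q:=q^3,\qquad h_j:=Q^{-j},\qquad \Sigma:=\{(0,0),(\pm1,0),(0,\pm1)\}.
$$
A {\em label of level $j$}, $1\le j\le k$, is a triple $\omega_j=(e,\sigma,\kappa)$.
Here $e$ is an edge, $\sigma\in\Sigma$ is a slope, and $\kappa\in h_{j+1}\bZ/h_j\lambda_e\bZ$ is an offset.
Its {\em height} over a point $y\in\bT^2$ is
$$
u_j(y,\omega_j):=\gamma_e\Big(\frac{\kappa+\sigma\cdot y}{h_j}\Big)\in F.
$$
This is well defined because $h_j\lambda_e$ divides $1$. Clearly,
\begin{equation}\label{lip}
h_j\,d_F\big(u_j(y,\omega_j),u_j(y',\omega_j)\big)\le\|y-y'\|.
\end{equation}
Let $X=X(Y,k,q)$ be the set of all $x=(y,\omega)$, where $y\in(h_{k+1}\bZ/\bZ)^2$ and $\omega=(\omega_1,\dots,\omega_k)$.
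We write $u_j(x):=u_j(y,\omega_j)$ and define
\begin{equation}\label{metric}
\rho(x,x'):=\max\Big\{\|y-y'\|,\ \max_jh_j\,d_F\big(u_j(x),u_j(x')\big),\
\max_jh_{j+1}\mathbf 1_{\{\omega_j\ne\omega'_j\}}\Big\}.
\end{equation}
By (\ref{lip}), each sheet $\{\omega=\hbox{const}\}$ is isometric to the base grid.

\begin{lemma}\label{lem:doub}
The space $X$ is $K^C$-doubling, has diameter at most $1$, and has size at most $q^{Ck}$.
\end{lemma}

\noindent
{\bf Proof.}
There are at most $Q^{2k+2}(5m^6Q)^k$ points, and nonzero distances lie in $[h_{k+1},1]$.
It remains to split a ball with center $x=(y,\omega)$ and radius $r$ into $K^C$ sets of diameter at most $r/2$.

First split it according to the base point, into $16$ sets on which $\|y'-y''\|\le r/2$.
If $h_{j+1}>r$, the label of level $j$ is constant on the ball, and by (\ref{lip}) level $j$ needs no further splitting.
If $h_j\le r/2$, both terms of level $j$ in (\ref{metric}) are at most $r/2$.
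At most two levels remain.
For each of them we split according to $u_j$, using the doubling property of $F$,
into $K^C$ sets on which the height term is at most $r/2$.

The label term exceeds $r/2$ only if $r<2h_{j+1}$, and in that case we also split according to the label.
If $(y',\omega')$ is in the ball, then by (\ref{lip}) the point $u_j(y,\omega'_j)$ is within $2r/h_j<4/Q$ of $u_j(x)$.
All periods are at least $1/Q$, so by Lemma~\ref{lem:fibre}\,(ii) at most $K^C$ edges come that close to $u_j(x)$.
There are five slopes. Given the edge and the slope, the lower bound $1/8$ on the speed leaves at most $130$ offsets.
Hence at most $K^C$ labels occur. \qed

\subsection{Growth of the stretch}

The following estimate is the heart of the proof.

\begin{proposition}\label{prop:key}
For every $0<\alpha\le1$ there is a constant $C_\alpha\ge1$ with the following property.
Let $q\ge C_\alpha mk^{2/\alpha}$, and let $\rho'$ be a metric on $X(Y,k,q)$ such that
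$D^{-1}\rho\le\rho'\le\rho$ and $(\rho')^\alpha$ is N.D. Put
$$
\eps:=\min\{1,b_1(Y)/D\}\quad\hbox{if}\ \alpha=1,\qquad\qquad \eps:=1/D\quad\hbox{if}\ \alpha<1.
$$
Then $k\eps^2\le C_\alpha D^{1-\alpha}$.
\end{proposition}

\noindent
{\bf Proof.}
We may assume that $D^{1-\alpha}\le k\eps^2$. Then
\begin{equation}\label{large}
q\ge C_\alpha m\,\eps^{-2}\qquad\hbox{and}\qquad D^{1-\alpha}q^{-\alpha/2}\le C_\alpha^{-\alpha/2}\eps^2 .
\end{equation}
In this proof $c$ and $C$ may depend on $\alpha$, but not on $C_\alpha$, which will be taken large.

Let $\omega$ be random, with independent labels $\omega_i=(e_i,\sigma_i,\kappa_i)$.
The edge $e_i$ has law $\varpi$. Given $e_i$, the slope and the offset are independent and uniform.
Let $\theta$ be uniform on the unit circle.
Put $s_j:=qh_{j+1}$ for $0\le j\le k$.
We fix a level $j\in\{1,\dots,k\}$ and work with the scales
$$
\eta:=h_{j+1},\qquad s:=s_j=q\eta,\qquad R:=q^2\eta,\qquad h_j=qR,\qquad S:=s_{j-1}=q^2R.
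$$
All of them are powers of $2$, and $S\le1/2$.

\medskip\noindent
{\em Step 1. The slab.}
Let $\fl{\cdot}$ denote rounding down to $\eta\bZ$, coordinate by coordinate.
For $p=(y,u)\in\bR^2\times\bR$, let $\Phi(p)\in X$ be the point with base point $\fl y$ and labels $\omega$,
except that $\omega_j$ is replaced by $(e_j,0,\fl u)$.
The map $\Phi$ is $\bZ^3$-periodic. By (\ref{lip}), $\rho(\Phi(p),\Phi(p'))$ is at most $\|\fl p-\fl{p'}\|$,
and it is at least the distance of the base points.
Let $p$ be uniform in $[0,1)^3$ and independent of $\omega$, and put
$$
A(z):=\rho'\big(\Phi(p),\Phi(p+z)\big),\qquad \psi(z):=\bE\,A(z)^\alpha,\qquad z\in\bR^3.
$$
Since $\bE|\fl{u+t}-\fl u|=|t|$, we have
\begin{equation}\label{upper}
A(z)\le\|z\|+\eta,\qquad \bE A(z)\le|z_1|+|z_2|+|z_3|.
\end{equation}
In particular, by Jensen's inequality, $\psi(v,t)\le2|v|^\alpha$ for $|t|\le|v|/2$.
Also, for $s\le r\le S$ and all $t$,
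\begin{equation}\label{lower}
A(r\theta,t)\ge\frac{r/\sqrt2-\eta}D\ge\frac r{2D}.
\end{equation}
Write $\rho'(x,x')^\alpha=\|\Xi(x)-\Xi(x')\|^2$ with $\Xi$ taking values in a Hilbert space.
Parseval's identity for $\Xi\circ\Phi$ on $\bR^3/\bZ^3$ shows that $\psi$ has the form required in Lemma~\ref{lem:sub}.

\medskip\noindent
{\em Step 2. The vertical direction is stretched.}
Put $C_1:=4160\cdot52^{1/\alpha}$, and let $T$ be the power of $2$ with $C_1/\eps\le T/R<2C_1/\eps$. We claim that
\begin{equation}\label{vert}
\psi(0,T)\ge26R^\alpha.
\end{equation}
Let $L_e:=h_j\lambda_e/2$, so that $L_e\ge qR/(4m)$.
By (\ref{large}) we have $T\le L_e/2$. Hence $T$ divides $L_e$, and $\eta$ divides $T$.

Suppose first that $\alpha<1$.
With probability at least $1/2$, the interval $(\fl u,\fl u+T)$ contains no multiple of $L_{e_j}$.
On that event $A(0,T)\ge T/(8D)$, by Lemma~\ref{lem:fibre}\,(i). This gives (\ref{vert}).

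Suppose now that $\alpha=1$. For each $a\in V$ fix a label of level $j$ with slope $0$ and height $a$.
Let $x_a$ be the point with base point $\fl y$ and labels $\omega$, except that $\omega_j$ is replaced by this label. Then
$$
\delta(a,a'):=Dh_j^{-1}\,\bE\rho'(x_a,x_{a'})
$$
is an N.D. metric on $V$, and $\delta\ge d_F$.
Condition on $e_j=e$, with endpoints $a=\gamma_e(0)$ and $a'$.
For $0\le u_0<T$, the chain of points $\Phi(y,u_0+iT)$, $0\le i\le L_e/T$,
starts within distance $T$ of $x_a$ and ends within distance $T$ of $x_{a'}$.
Its continuation to $i=2L_e/T$ ends within distance $T$ of $x_a$.
Apply the triangle inequality to both halves, and average over $u_0$, $y$ and the other labels. We get
$$
\frac{L_e}T\,\bE\big[A(0,T)\mid e_j=e\big]\ge\frac{h_j\delta(e)}D-2T.
$$
Since $h_j|e|/L_e\ge1/8$, Lemma~\ref{lem:fibre}\,(iii) and (\ref{large}) yield
$$
\psi(0,T)\ge T\Big(\frac{b_1(Y)}{80D}-\frac{8mT}{qR}\Big)\ge\frac{T\eps}{160}\ge26R.
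$$
This proves (\ref{vert}).

We now apply Lemma~\ref{lem:sub} to $R^{-\alpha}\psi(Rz)$ and pass to polar coordinates. With
$$
\Theta(r):=r^{-\alpha}\,\bE_\theta\bE_w\big[\psi(r\theta,r\,w\cdot\theta)-\psi(r\theta,0)\big]\le2,
$$
the result is
\begin{equation}\label{gain}
\int_0^\infty\Theta(rR)\,r^{\alpha-1}\exp(-r^2/2)\,dr\ \ge\ \frac{R^2}{2\pi T^2}\ \ge\ c\,\eps^2.
\end{equation}

\medskip\noindent
{\em Step 3. Subdivision.}
Put $\Lambda:=\alpha(2D)^{1-\alpha}\le2D^{1-\alpha}$.
For a convex, nondecreasing, Lipschitz function $g$ on $[0,\infty)$, define
$$
J_g(r,\theta,\tau):=\frac12\sum_\pm\bE\,g\Big(\frac{A(r\theta,\pm r\tau)}r\Big),
$$
the expectation being over $p$ and $\omega$. We claim that if $g$ is $\Lambda$-Lipschitz, then
\begin{equation}\label{refine}
J_g(r,\theta,\tau)\le J_g(r',\theta,\tau')+\frac{2\Lambda r'}r
\qquad\hbox{for}\quad\eta\le r'\le r,\quad|\tau|\le|\tau'|\le1.
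\end{equation}
Let $N$ be the integer part of $r/r'$.
Since $r|\tau|\le(N+1)r'|\tau'|$, there are integers $N_\pm\ge0$ with $N_++N_-=N$ such that
$$
(r\theta,r\tau)=N_+(r'\theta,r'\tau')+N_-(r'\theta,-r'\tau')+z',\qquad\|z'\|\le r'.
$$
The triangle inequality for $\rho'$ and (\ref{upper}) give
$$
\frac{A(r\theta,r\tau)}r\le\frac1N\sum_{i=1}^N\frac{A_i}{r'}+\frac{2r'}r.
$$
Here, by translation invariance of $p$ modulo $\bZ^3$, exactly $N_\pm$ of the $A_i$ have the law of $A(r'\theta,\pm r'\tau')$.
Apply $g$ and use convexity. Do the same for $-\tau$, with $N_+$ and $N_-$ exchanged, and average. This proves (\ref{refine}).

Next, put
$$
\Delta_g(\theta):=\frac15\sum_{\sigma\in\Sigma}\big[J_g(s,\theta,\sigma\cdot\theta)-J_g(S,\theta,0)\big].
$$
By (\ref{refine}) each of the five brackets is at least $-2\Lambda s/S$.
Hence each is at most $5\Delta_g(\theta)+8\Lambda s/S$.
Choose $\sigma\in\Sigma$ with $|\sigma\cdot\theta|\ge1/2$.
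For $s\le r\le S$ and $|\tau|\le1/2$, two more uses of (\ref{refine}) give
$$
J_g(S,\theta,0)-\frac{2\Lambda r}S\ \le\ J_g(r,\theta,\tau)\ \le\ J_g(s,\theta,\sigma\cdot\theta)+\frac{2\Lambda s}r.
$$
This range of $\tau$ includes $0$, and therefore
\begin{equation}\label{osc}
\big|J_g(r,\theta,\tau)-J_g(r,\theta,0)\big|\le5\Delta_g(\theta)+10\Lambda\Big(\frac sr+\frac rS\Big).
\end{equation}

\medskip\noindent
{\em Step 4. The gain at level $j$.}
Let $g_1(t):=\Lambda t$. Let $g_2(t):=\Lambda t-t^\alpha$ for $t\ge1/(2D)$, extended continuously by a constant to $[0,1/(2D)]$.
Both functions are convex, nondecreasing and $\Lambda$-Lipschitz. (For $\alpha=1$ we have $g_2=0$.) Put
$$
\varphi:=g_1+g_2,\qquad\Delta:=\bE_\theta\Delta_\varphi(\theta)=\bE_\theta\big[\Delta_{g_1}(\theta)+\Delta_{g_2}(\theta)\big].
$$
For $s\le r\le S$, (\ref{lower}) shows that $g_1(t)-g_2(t)=t^\alpha$ at all values $t=A(r\theta,\cdot)/r$.
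The variable $w\cdot\theta$ is symmetric and bounded by $1/2$. So (\ref{osc}), applied to $g_1$ and to $g_2$, yields
$$
\Theta(r)\le5\Delta+20\Lambda\Big(\frac sr+\frac rS\Big),\qquad s\le r\le S.
$$
We insert this bound in (\ref{gain}) for $1/q\le r\le q^2$, where $1/(qr)\le(qr)^{-\alpha/2}$,
and use $\Theta\le2$ elsewhere. It follows that
$$
c\,\eps^2\le C\max\{\Delta,0\}+CD^{1-\alpha}q^{-\alpha/2}.
$$
By (\ref{large}), if $C_\alpha$ is large enough, then
\begin{equation}\label{delta}
\Delta\ge c\,\eps^2.
\end{equation}

\medskip\noindent
{\em Step 5. Summation over the levels.}
Let $\fl{\cdot}_*$ denote rounding down to $h_{k+1}\bZ^2$, and let $y$ be uniform in $[0,1)^2$. Put
$$
B(v):=\rho'\big((\fl y_*,\omega),(\fl{y+v}_*,\omega)\big),\qquad
P(r):=\bE\,\varphi\Big(\frac{B(r\theta)}r\Big),
$$
the expectation being over $y$, $\omega$ and $\theta$.
The function $P$ measures the stretch along the sheets, and it does not depend on $j$.
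We compare it with the slab at the scales $S$ and $s$, recalling that $\varphi$ is $2\Lambda$-Lipschitz.

For every $u$, the point $(\fl y_*,\omega)$ is within distance $h_j$ of $\Phi(y,u)$.
Hence $|B(v)-A(v,0)|\le2h_j$, and
$$
\big|P(S)-\bE_\theta J_\varphi(S,\theta,0)\big|\le4\Lambda/q.
$$

For the scale $s$, take $u:=\kappa_j+\sigma_j\cdot y+u'$, where $u'$ is uniform in $[0,\eta)$ and independent of the rest.
Given $y$, $e_j$, $\sigma_j$ and the other labels, $u$ is uniform modulo $h_j\lambda_{e_j}$.
The map $\Phi$ depends on $u$ only through this residue, and on $\omega_j$ only through $e_j$.
So, given $\sigma_j=\sigma$, the variable
$$
A':=\rho'\big(\Phi(y,u),\Phi(y+v,u+\sigma_j\cdot v)\big)
$$
has the law of $A(v,\sigma\cdot v)$.
By (\ref{metric}), the two points in $A'$ are within distance $3\eta$ of $(\fl y_*,\omega)$ and $(\fl{y+v}_*,\omega)$, respectively.
Thus $|B(v)-A'|\le6\eta$. Since $\Sigma=-\Sigma$, we obtain
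$$
\Big|P(s)-\frac15\sum_{\sigma\in\Sigma}\bE_\theta J_\varphi(s,\theta,\sigma\cdot\theta)\Big|\le12\Lambda/q.
$$

These two estimates, together with (\ref{delta}) and (\ref{large}), give
$$
P(s_j)-P(s_{j-1})\ge\Delta-16\Lambda/q\ge c\,\eps^2,\qquad j=1,\dots,k.
$$
On the other hand $0\le B(r\theta)/r\le2$ for $r\ge h_{k+1}$, so that $P(s_k)-P(s_0)\le4\Lambda\le8D^{1-\alpha}$.
Summing over $j$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:amp} and of Parts (a) and (b) of Theorem~\ref{MAIN}}

{\bf Proof of Theorem~\ref{thm:amp}.}
Let $C'\ge4$ be a valid constant in Proposition~\ref{prop:key} for $\alpha=1$. If $k\le C'$, take $X=Y$.
Otherwise take $X=X(Y,k,q)$, where $q$ is the least power of $2$ with $q\ge C'mk^2$.
Lemma~\ref{lem:doub} gives the bounds on the size and on the doubling constant.
For every admissible $D$, Proposition~\ref{prop:key} gives
$\min\{1,b_1(Y)/D\}^2\le C'/k<1$. Hence $D\ge b_1(Y)\sqrt{k/C'}$. \qed

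\medskip\noindent
{\bf Proof of Part (a).}
Since $b_1\le b_\alpha\le b_2$, the upper bound is Proposition~\ref{prop:known}\,(a),
and it suffices to prove the lower bound for $\alpha=1$.
Let $\cG(n,K)$ be the supremum of $b_1(M)^2$ over the $K$-doubling spaces $M$ of size at most $n$. We first show that
\begin{equation}\label{iter}
\frac{\cG(n,K^{C_0})}{\log n}\ge c\,\frac{\cG(m,K)}{\log m}
\qquad\hbox{if}\quad\max\{2,\log n\}\le m\le n.
\end{equation}
Let $k$ be the integer part of $\log n/(2C_0\log m)$.
If $k=0$, then (\ref{iter}) follows from the monotonicity of $\cG$.
Otherwise $k\ge\log n/(4C_0\log m)$ and $k\le m$, so that $(mk)^{C_0k}\le n$.
Then (\ref{iter}) follows from Theorem~\ref{thm:amp}.

We may assume $K_0\ge3$. We claim that, for $\ell\ge1$ and $K_0\le K\le n$,
\begin{equation}\label{claim}
\frac{\cG\big(n,K^{C_0^{\ell-1}}\big)}{\log n}\ge c^\ell\,\frac{(\log K)^2}{\max\{\log K,\log^{(\ell)}n\}}.
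\end{equation}
For $\ell=1$ this is Proposition~\ref{prop:known}\,(b).
To pass from $\ell$ to $\ell+1$, apply (\ref{iter}) with $m:=\max\{K,\log n\}$ and with $K^{C_0^{\ell-1}}$ in place of $K$.
Then apply (\ref{claim}) with $m$ in place of $n$, and note that $\log^{(\ell)}m\le\max\{\log K,\log^{(\ell+1)}n\}$.

Finally, use (\ref{claim}) with $K^{1/C_0^{\ell-1}}$ in place of $K$.
This gives the lower bound, with $K_\ell:=K_0^{C_0^{\ell-1}}$. \qed

\medskip\noindent
{\bf Proof of Part (b).}
Let $Y$ have two points, take $m=K=2$, and write $X_{k,q}:=X(Y,k,q)$.
By Lemma~\ref{lem:doub}, all these spaces are $K_*$-doubling with an absolute $K_*$.
For $0<\alpha\le1$, Proposition~\ref{prop:key} gives
\begin{equation}\label{frac}
b_\alpha(X_{k,q})\ge(k/C_\alpha)^{1/(3-\alpha)}\qquad\hbox{if}\quad q\ge2C_\alpha k^{2/\alpha}.
\end{equation}
For the least admissible $q$ and $k\ge2$, the space has at most $\exp(C'_\alpha k\log k)$ points.
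It remains to take for $k$ the integer part of $\log n/(C'_\alpha\log\log n)$, with $C'_\alpha\ge1$. \qed

\section{A Dirichlet space without fractional Brownian fields}\label{sec:dir}

Here we prove Part (c) of Theorem~\ref{MAIN}.

\subsection{A compact doubling space}

List the spaces $X_{k,q}$ in a sequence $X^{(1)},X^{(2)},\dots$ in which each appears infinitely often.
Let $W$ be the disjoint union of the $X^{(i)}$ and one more point $o$.
On $X^{(i)}$ we use its metric multiplied by $2^{-i}$.
The distance from a point of $X^{(i)}$ to $o$, or to a point of a later piece, is $2^{-i}$.
Then $W$ is a compact metric space.

It is also $(K_*+1)$-doubling.
Indeed, a ball of radius $r$ centered in a piece with $2^{-i}>r$ lies in that piece.
Any other ball of radius $r$ lies in the union of $B(o,r/2)$ and at most one more piece, whose diameter is at most $r$.

\subsection{The Dirichlet structure}

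A compact doubling metric space carries a doubling measure \cite{LuS}.
We may therefore apply the following theorem of Bj\"orn, Bj\"orn and Shanmugalingam \cite[Theorem~1.1 and \S4]{BBS}.

\smallskip
{\em Let $W$ be a compact metric space with a doubling measure.
There is a bounded metric graph, a uniformized hyperbolic filling of $W$, whose completion $(M,\rho)$ has these properties.
The set of points added in the completion is bi-Lipschitz equivalent to $W$.
The space $M$ carries a doubling measure $\mu$ that supports a $1$-Poincar\'e inequality.
This measure is concentrated on the graph, and on each edge it is comparable to arc length.}
\smallskip

The space $M$ is compact and geodesic.
The minimal weak upper gradient of a function $f$ in the Newtonian space $N^{1,2}(M,\mu)$ is $|f'|$,
where the derivative is taken along the edges.
Hence $\cE(f):=\int|f'|^2d\mu$ is a closed quadratic form, and it is Markovian and strongly local.

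We use two standard facts about complete geodesic spaces with a doubling measure and a $1$-Poincar\'e inequality
(see \cite[Chapters 4 and 5]{BB}).
Lipschitz functions are dense in $N^{1,2}$, so $\cE$ is regular.
Also, the $L^2$ Poincar\'e inequality of Section~\ref{sec:setting} holds.

A continuous function with $|f'|\le1$ is $1$-Lipschitz on the graph, and hence on $M$.
The function $\rho(\cdot,y)$ is one of these. So the intrinsic distance is $\rho$, and $M$ is a compact Dirichlet space.

\subsection{Proof of Part (c) of Theorem~\ref{MAIN}}

The space $M$ contains rescaled copies of all the $X_{k,q}$, with uniformly bounded distortion.
By (\ref{frac}), $b_\alpha(M)=\infty$ for $0<\alpha\le1$, and hence for all $\alpha>0$.

Now let $\rho'$ and $f$ be as in the statement, and let $\beta>0$ be the index of $\chi(r):=f(0)-f(r)$.
Suppose that $f(\rho')$ is a covariance. Then $\chi(\rho')$ is N.D.

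Fix $k$ and $q$, and consider the copies of $X_{k,q}$ in $M$, at scales $t=2^{-i}\to0$.
On these copies $\rho'/t$ is equivalent to the metric of $X_{k,q}$, with constants independent of $k$, $q$ and $t$.
Since $X_{k,q}$ is finite, $\rho'/t$ converges along a subsequence to a metric $\rho''$ that satisfies the same bounds.
Regular variation is uniform on compact subsets of $(0,\infty)$ (see \cite[Theorem~1.2.1]{BGT}).
Hence $\chi(\rho')/\chi(t)$ converges to $(\rho'')^\beta$, which is therefore N.D.

It follows that, for $\alpha:=\min\{\beta,1\}$, the costs $b_\alpha(X_{k,q})$ are bounded independently of $k$ and $q$.
This contradicts (\ref{frac}). \qed

\begin{remark}
The hypothesis on $f$ holds for the Mat\'ern, powered exponential, generalized Cauchy and Wendland functions,
whatever their smoothness and range.
None of them gives a covariance on $M$ for any equivalent distance.
The covariances that are functions of the generator of $\cE$, to which the theory of \cite{KOPP} applies, remain available on $M$.
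\end{remark}

\section{The examples of $L^1$ metrics and approximate Brownian motion}\label{sec:ex}

\subsection{Embeddings in $L^1$}

The metric of $L^1$ is N.D., and Hilbert space embeds isometrically in $L^1$.
So the least distortion of an embedding of $M$ in $L^1$ lies between $b_1(M)$ and $b_2(M)$.
Theorem~\ref{MAIN}\,(a) then gives the following case of the conjecture in \cite[\S1.2]{NY}.

\begin{corollary}
Fix $\ell\ge1$. If $K_\ell\le K\le n$ and $\log K\ge\log^{(\ell)}n$, then the largest $L^1$ distortion of a
$K$-doubling space with at most $n$ points is of order $\sqrt{\log K\log n}$, with constants depending only on $\ell$.
\end{corollary}

\subsection{Approximate Brownian motion}

By Assouad's theorem \cite{Assouad}, the square root of a $K$-doubling metric embeds in Hilbert space
with distortion depending only on $K$.
We combine this with Theorem~\ref{MAIN}\,(a) for $K=K_\ell$.

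\begin{corollary}
For every $\ell\ge1$ there is a constant $C_\ell$ with the following property.
For all large $n$ there is a metric space $(M,\rho)$ with at most $n$ points that carries a centered Gaussian process with
$$
\rho(x,y)\le\bE(Z_x-Z_y)^2\le C_\ell\,\rho(x,y),\qquad x,y\in M,
$$
and for which
$$
b_1(M)\ge C_\ell^{-1}\sqrt{\log n/\log^{(\ell)}n}.
$$
\end{corollary}

This improves the bound $(\log n)^{1/4-o(1)}$ of \cite{LM}.
It is optimal up to the iterated logarithm, even among spaces that are not doubling.
Indeed, by \cite{CNR}, every $n$-point space carrying such a process has $b_2(M)\le C\sqrt{\log n}$,
with $C$ depending only on $C_\ell$.

\end{document}
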